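# Efficient Parametric Empirical Bayes in Linear Regression under Proportional Asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study empirical Bayes estimation of a parametric i.i.d. prior in linear regression with $n$ observations, $p$ coefficients and an i.i.d. sub-Gaussian design. Lee and Deb identified the optimal limiting variance when $p=o(n^{2/3})$. We treat $p/n\to\gamma\in[0,\infty)$ at any noise level. For every $\gamma$ outside a countable set of phase transitions, we prove local asymptotic normality, compute the limiting Fisher information, and show that the maximum marginal likelihood estimator is efficient. The information is that of a scalar Gaussian channel plus an explicit rank-one term. The exceptional set cannot be removed. We also attain the bound in polynomial time when $p=o(n)$, and for Gaussian designs in the regime where approximate message passing is optimal and stable. The main tool is a central limit theorem for additive functionals of the posterior that needs no high-temperature or log-concavity condition.

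## 1 Introduction

We work with the Bayesian linear model
$$y=X\beta^\star+\sigma\varepsilon,\qquad \varepsilon\sim N(0,I_n),\qquad \beta_1^\star,\dots,\beta_p^\star\overset{iid}{\sim}\mu_{\theta_0},\tag{1}$$
where $X\in\mathbb R^{n\times p}$, the noise level $\sigma>0$ is known, and $\theta_0\in\Theta\subset\mathbb R^k$ is unknown. The columns of $X$ have norm close to one. No single coefficient can then be recovered, and posterior inference depends on the prior even in the limit. We ask two questions:

(a) What is the *smallest limiting variance* with which $\theta_0$ can be estimated?

(b) Which estimators attain it, and can they be *computed*?

Lee and Deb [14] answered both for $p=o(n^{2/3})$, with a lower bound for bounded priors. Their variational estimator develops a dominant bias beyond this threshold, and debiasing extends its normal limit to $p=o(n^{3/4})$. The limiting variance there is that of the sequence model, as if $X^\top X=I_p$. When $p\asymp n$ this reduction fails, and the posterior can undergo phase transitions.

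### 1.1 Organization and summary of main results

Section 2 defines the estimators and an explicit matrix $\mathcal V$. The results of Section 3 can be summarized as follows.

**Theorem.** *Suppose Assumptions 3.1–3.3 hold, with $p/n\to\gamma\in[0,\infty)$. The maximum marginal likelihood (MML) estimator is $\sqrt p$-consistent. For $\gamma=0$ and for all but countably many $\gamma>0$, the model is locally asymptotically normal with information $\mathcal V$, and*
$$\sqrt p\,(\hat\theta^{\sf MML}-\theta_0)\mid X\xrightarrow{d}N(0,\mathcal V^{-1}).$$
*Polynomial-time estimators attain this variance when $\gamma=0$, and approach it arbitrarily closely under Assumption 3.4.*

Section 4 states the posterior central limit theorem behind these results, and Section 5 lists what remains open. Proofs are in the Appendix.

### 1.2 Related works

**1.2.1 Prior estimation in regression.** Consistency of mean-field empirical Bayes is studied in [17], and adaptive Langevin dynamics with $p\asymp n$ in [7]. Han and Zhang [10] obtain nearly optimal nonparametric rates from the composite likelihood of the least squares estimator. Our score for $\gamma=0$ uses the same composite likelihood. Fan, Shen, Wang and Wu [8] give a moment method that is consistent even for $n=p^{1-o(1)}$. These works concern consistency and rates. Variance components under a Gaussian working likelihood are treated in [5]. We know of no earlier efficiency theory for general prior families when $p\asymp n$.

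**1.2.2 Message passing.** Approximate message passing (AMP) with adaptive prior parameters is consistent [12]. We use the conditioning method of [2, 3], in a finite-sample form related to [19]. Our coercivity estimate is analogous to the local convexity of the TAP free energy in [4].

**1.2.3 Posterior fluctuations.** The limiting posterior overlap is known [1, 18], and we take it as an input. Posterior CLTs for linear statistics appear in [15] for $p=o(n^{2/3})$, and finite-dimensional marginals in [20]. Our proof is a cavity argument [21]; see [6] for its use in the spiked Wigner model. The idea that added observations control posterior correlations on average comes from [16, 18]. The passage to efficiency follows [11, 13].

### 1.3 Notation

We write $\|\cdot\|$ for the Euclidean or operator norm. The statement $Y\mid\mathcal G\xrightarrow{d}\mathsf Q$ means that the conditional law converges weakly to $\mathsf Q$, in probability. Limits are taken as $p\to\infty$.

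**Definition 1.1 (Scalar channel).** For a prior $\mu$ and $\lambda>0$, let $R=B+Z/\sqrt\lambda$, with $B\sim\mu$ and $Z\sim N(0,1)$ independent. Set
$$M=\mathbb E[Z\mid R],\quad \tilde Z=Z-M,\quad v=\operatorname{Var}(Z\mid R),\quad \operatorname{mmse}(\lambda)=\mathbb E\operatorname{Var}(B\mid R)=\mathbb Ev/\lambda .$$
We write $[f,g]=\mathbb E\operatorname{Cov}(f,g\mid R)$, where a function $g$ of one variable stands for $g(B)$.

## 2 Marginal likelihood and one-step empirical Bayes

Let $\ell(\theta;\cdot)$ be the log-density of $\mu_\theta$ and $I(\theta)$ its Fisher information. The MML estimator $\hat\theta^{\sf MML}$ is any maximizer over $\Theta$ of
$$\mathcal L(\theta)=\int e^{-\|y-X\beta\|^2/2\sigma^2}\,\mu_\theta^{\otimes p}(d\beta).$$
The normalized score is a posterior mean:
$$\Delta(\theta):=\frac{\nabla\log\mathcal L(\theta)}{\sqrt p}=\mathbb E_\theta[T(\theta)\mid X,y],\qquad T(\theta):=\frac1{\sqrt p}\sum_{i=1}^p\nabla\ell(\theta;\beta_i).$$

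**Definition 2.1 (Information).** For a possibly vector-valued $g\in L^2(\mu)$, set
$$\rho(g)=[g,\tilde Z^2],\qquad \Lambda=\mathbb E[v+v^2-vM^2],\qquad w(g)=[g,g]-\frac{\gamma\,\rho(g)\rho(g)^\top}{2-\gamma\Lambda}.\tag{2}$$
With $\mu=\mu_\theta$ and $s=\nabla\ell(\theta;\cdot)$, define
$$\boxed{\ \mathcal V(\theta,\lambda,\gamma):=I(\theta)-w(s)=\operatorname{Var}\big(\mathbb E[s(B)\mid R]\big)+\frac{\gamma\,\rho(s)\rho(s)^\top}{2-\gamma\Lambda}.\ }\tag{3}$$

Our computable estimators correct a pilot estimator by an approximate score.

**Definition 2.2 (Pilot).** Let $\hat\tau^2=\min\{\|y\|^2/n,\ \sigma^2+\frac pn\sup_\theta\mathbb E_\theta B^2\}$ and
$$\hat\varphi(\omega)=e^{\omega^2\hat\tau^2/2}\,\frac1p\sum_{i=1}^pe^{\mathrm i\omega(X^\top y)_i}.$$
Let $\vartheta$ minimize $\max_{\omega\in\Omega}|\hat\varphi(\omega)-\mathbb E_\theta e^{\mathrm i\omega B}|$ over the grid $\Theta\cap p^{-1/2}\mathbb Z^k$. Here $\Omega$ is a finite set depending only on the prior family (Lemma A.2).

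**Definition 2.3 (Approximate scores).**

(a) *Least squares.* With $\hat\beta=(X^\top X)^{-1}X^\top y$ and $\tau_i^2=\sigma^2[(X^\top X)^{-1}]_{ii}$, set
$$U^{\sf LS}(\theta)=p^{-1/2}\sum_i\mathbb E_\theta[\nabla\ell(\theta;B)\mid B+\tau_iZ=\hat\beta_i].$$

(b) *AMP.* Rescale and translate so that $\sigma=1$ and $\mathbb E_\theta B=0$. Put $b_0=1+\frac pn\mathbb E_\theta B^2$ and $b_{j+1}=1+\frac pn\operatorname{mmse}(1/b_j)$. Let $\eta_j(r)=\mathbb E_\theta[B\mid B+\sqrt{b_j}Z=r]$. Starting from $m^0=0$ and $z^0=y$, iterate
$$r^j=m^j+X^\top z^j,\qquad m^{j+1}=\eta_j(r^j),\qquad z^{j+1}=y-Xm^{j+1}+\frac{b_{j+1}-1}{b_j}z^j .$$
Fix $t\ge1$. Let the columns of $O_m$ and $O_z$ be orthonormal bases of $\operatorname{span}(m^1,\dots,m^t)$ and $\operatorname{span}(z^0,\dots,z^t)$. Define
$$S(\beta)=\left(\frac{\|\beta-m^t\|^2-n(b_t-1)}{b_t\sqrt{2n}},\ \ \frac{O_m^\top(\beta-m^t)}{\sqrt{b_t}},\ \ O_z^\top\Big(y-X\beta-\frac{z^t}{b_t}\Big)\right).$$
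Let $\Pi$ be the product of the scalar posteriors given $B+\sqrt{b_t}Z=r_i^t$. Write $(\bar T,\bar S)$ and $\Sigma$ for the mean and covariance of $(T(\theta),S)$ under $\Pi$. With $J=\operatorname{diag}(I_{t+1},-I_{t+1})$, set
$$U_t(\theta)=\bar T+\Sigma_{TS}(J-\Sigma_{SS})^{-1}\bar S .$$

The one-step estimators are
$$\hat\theta^{\sf LS}=\vartheta+\frac{\mathcal V(\vartheta,\sigma^{-2},0)^{-1}U^{\sf LS}(\vartheta)}{\sqrt p},\qquad \hat\theta_t^{\sf AMP}=\vartheta+\frac{\mathcal V(\vartheta,1/b_t,p/n)^{-1}U_t(\vartheta)}{\sqrt p},$$
the second in the rescaled model. They are defined arbitrarily when a matrix is singular. Both need only polynomially many arithmetic operations and low-dimensional integrals.

## 3 Prior recovery and Fisher optimality

**Assumption 3.1 (Random design).** The variables $\sqrt nX_{ji}$ are i.i.d. from a fixed sub-Gaussian law with mean zero and variance one, and $p/n\to\gamma\in[0,\infty)$.

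**Assumption 3.2 (Prior regularity).** The set $\Theta$ is compact and convex. The measures $\mu_\theta$ are distinct and have densities $e^{\ell(\theta;u)}$ with respect to a common measure. The map $\theta\mapsto\ell(\theta;u)$ is $C^2$, with $\|\nabla\ell\|+\|\nabla^2\ell\|\le C(1+|u|)^C$. Also $I(\theta)\succ0$ on $\Theta$, and $\sup_\theta\mathbb E_\theta|B|^q<\infty$ for all $q$.

**Assumption 3.3 (Well-specified model).** The data follow (1), with $X,\beta^\star,\varepsilon$ independent and $\theta_0\in\operatorname{int}\Theta$.

Assumption 3.2 permits differentiation under the integral sign, so Bartlett's identities hold. It covers Bernoulli, spike-and-slab and regular Gaussian mixture families. Compared with [14], we add convexity and uniformity of the moments over $\Theta$. We drop bounded support, third derivatives and the conditions on tilted priors.

**Definition 3.1 (Regular aspect ratio).** For $\mu=\mu_{\theta_0}$, call $\gamma$ *regular* if the replica-symmetric potential
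$$\Phi(\lambda)=\gamma\int_0^\lambda\operatorname{mmse}(u)\,du+\sigma^2\lambda-\log\lambda$$
has a unique global minimizer $\lambda_\star$. We then write $\mathcal V=\mathcal V(\theta_0,\lambda_\star,\gamma)$ and $\Delta=\Delta(\theta_0)$.

**Lemma 3.1.** *The value $\gamma=0$ is regular, and so are all but countably many $\gamma>0$. At any minimizer of $\Phi$,*
$$\lambda^{-1}=\sigma^2+\gamma\operatorname{mmse}(\lambda),\qquad \gamma\,\mathbb Ev^2\le1,\qquad 2-\gamma\Lambda\ge\sigma^2\lambda .\tag{4}$$
*In particular, $\mathcal V\succ0$.*

### 3.1 Upper bound

**Theorem 3.2.** *Under Assumptions 3.1–3.3, $\sqrt p(\hat\theta^{\sf MML}-\theta_0)=O_P(1)$. If $\gamma$ is regular, then*
$$\sqrt p(\hat\theta^{\sf MML}-\theta_0)=\mathcal V^{-1}\Delta+o_P(1),\qquad \sqrt p(\hat\theta^{\sf MML}-\theta_0)\mid X\xrightarrow{d}N(0,\mathcal V^{-1}).$$

At $\gamma=0$ we have $\lambda_\star=\sigma^{-2}$, and $\mathcal V$ is the matrix $V(\theta_0)$ of [14]. Their bias vector $\kappa(\theta_0)$ equals $\frac12\sigma^2\mathbb E[B^2]\rho(s)$. Thus the quantity that biases the variational estimator also determines the extra information in (3).

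**Assumption 3.4 (Algorithmic regime).** The design is Gaussian and $\gamma>0$ is regular. The number $\lambda_\star$ is the smallest solution of the first equation in (4), and $\gamma\mathbb Ev^2<1$. The variance $\operatorname{Var}_\theta(B\mid R=r)$ is bounded in $r$, uniformly for $\theta$ near $\theta_0$ and $\lambda$ in compact subsets of $(0,\infty)$.

For Gaussian designs and log-concave priors this holds for all $\gamma,\sigma>0$. Indeed $v\le1$, so every critical point of $\Phi$ has $\gamma\mathbb Ev^2\le\gamma\mathbb Ev<1$ and is a strict local minimum.

**Theorem 3.3.** *Suppose Assumptions 3.1–3.3 hold.*

*(a) If $p=o(n)$, then $\sqrt p(\hat\theta^{\sf LS}-\hat\theta^{\sf MML})\xrightarrow{P}0$.*

*(b) Under Assumption 3.4, for every $\epsilon>0$,*
$$\lim_{t\to\infty}\limsup_{p\to\infty}\mathbb P\big(\sqrt p\,\|\hat\theta_t^{\sf AMP}-\hat\theta^{\sf MML}\|>\epsilon\big)=0 .$$

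**Example 3.1 (Gaussian variance).** Let $\mu_\theta=N(0,\theta)$ and $b=1/\lambda_\star$. Then $v=\theta/(\theta+b)$ and $\Lambda=2v^2$, so
$$\mathcal V=\frac1{2(\theta+b)^2}\Big(1+\frac{\gamma(1-v)^2}{1-\gamma v^2}\Big).$$
This agrees with the Marchenko–Pastur limit of the exact normalized information $\frac1{2p}\operatorname{tr}[H^2(\theta H+\sigma^2I_p)^{-2}]$, where $H=X^\top X$.

### 3.2 Lower bound

Let $\mathcal I_p(\theta_0)=p\,\mathbb E[\Delta\Delta^\top\mid X]$ be the Fisher information of $y$ given $X$.

**Theorem 3.4.** *Suppose Assumptions 3.1–3.3 hold and $\gamma$ is regular. Then $\mathcal I_p(\theta_0)/p\to\mathcal V$ in $L^1$, $\Delta\mid X\xrightarrow{d}N(0,\mathcal V)$, and for each $h\in\mathbb R^k$,*
$$\log\frac{\mathcal L(\theta_0+h/\sqrt p)}{\mathcal L(\theta_0)}=h^\top\Delta-\tfrac12h^\top\mathcal Vh+o_P(1).$$

By the convolution and local asymptotic minimax theorems [11, Ch. II], $N(0,\mathcal V^{-1})$ is therefore the optimal limit law.

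**Remark 3.1 (Regularity cannot be dropped).** Take the Bernoulli family at $\theta_0=1/2$. Symmetry gives $\rho(s)=0$, so $\mathcal V=4-16\operatorname{mmse}(\lambda_\star)$.

If every $\gamma$ were regular, $\gamma\mapsto\lambda_\star$ would be continuous and monotone onto $(0,\sigma^{-2}]$. By (4), $(1-\sigma^2\lambda)/(\lambda\operatorname{mmse}(\lambda))$ would then decrease on that interval. This fails for small $\sigma$, because $\lambda\operatorname{mmse}(\lambda)\to0$ as $\lambda\to\infty$.

At a non-regular $\gamma$, letting $p/n$ approach $\gamma$ slowly from the two sides gives two different limits for $\mathcal I_p/p$.

## 4 Consequences for the oracle posterior

The cavity analysis describes every additive functional of the posterior, of which the score is one case.

**Theorem 4.1.** *Suppose Assumption 3.1 holds, the prior $\mu$ is non-degenerate with all moments finite, and $\gamma$ is regular for $\mu$. For centered $g\in L^2(\mu;\mathbb R^k)$, let $T=p^{-1/2}\sum_ig(\beta_i^\star)$. Then, with $w(g)$ evaluated at $\lambda_\star$,*
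$$T-\mathbb E[T\mid X,y]\ \Big|\ X,y\ \xrightarrow{d}N(0,w(g)),\qquad \operatorname{Var}(T\mid X,y)\to w(g)\ \text{ in }L^1.$$

The term $[g,g]$ in (2) is the sum of the marginal posterior variances, divided by $p$. The second term collects the $p(p-1)$ covariances. Credible intervals for $\sum_ig(\beta_i)$ built from exact marginals alone are therefore too wide when $\gamma>0$ and $\rho(g)\ne0$.

The proof avoids a sharp overlap bound at a given $(n,p)$. We randomize $n$ and $p$ slightly, so that martingale orthogonality supplies the needed estimates. We then remove the randomization using monotonicity of information.

## 5 Discussion

(a) *Phase transitions.* At non-regular $\gamma$ we prove $\sqrt p$-consistency but do not identify the limit experiments.

(b) *Computation.* Theorem 3.2 holds even where AMP is suboptimal, but we give no polynomial-time efficient estimator there. Theorem 3.3(b) is also limited to Gaussian designs.

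(c) *Other models.* Unknown $\sigma$, correlated designs, misspecified priors and $p\gg n$ are not treated.

# Appendix

Appendix A derives the theorems from three auxiliary results. The first is proved in Appendix B. The other two, and Lemma 3.1, are proved in Appendix C.

## A Proof of main theorems

### A.1 Proof of Theorem 4.1

Rescale so that $\sigma=1$. By the Cramér–Wold device and continuity of $w$ on $L^2(\mu)$, we may take $g$ scalar and bounded. The variance claim follows from the weak limit by uniform integrability.

Take infinite independent arrays of design entries (scaled by $n^{-1/2}$), coefficients and noise variables. The *system $(N,P)$* is model (1) formed from the first $N$ rows and $P$ columns. Let $\mathcal F_{N,P}$ be generated by its responses, the first $N$ full rows of the design, and $(\beta_i^\star)_{i>P}$. These $\sigma$-fields increase in $N$ and decrease in $P$.

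**Proposition A.1.** *Let $(\alpha,\gamma')$ be uniform on a compact rectangle in $(0,\infty)^2$, independently of the arrays. Put $N=\lfloor\alpha n\rfloor$, $P=\lfloor\gamma'n\rfloor$ and $T_P=n^{-1/2}\sum_{i\le P}g(\beta_i^\star)$. Let $w_{\alpha,\gamma'}$ be the value of $w(g)$ at the minimizer of $\Phi$ for aspect ratio $\gamma'/\alpha$ and noise variance $1/\alpha$; it is defined almost surely. Then, for each $t$,*
$$\mathbb E\Big|\mathbb E\big[e^{\mathrm it(T_P-\mathbb E[T_P\mid\mathcal F_{N,P}])}\mid\mathcal F_{N,P}\big]-e^{-t^2\gamma'w_{\alpha,\gamma'}/2}\Big|\to0 .$$

For a $\sigma$-field $\mathcal G$, put
$$\mathrm{err}(\mathcal G)=\mathbb E\big|\mathbb E[e^{\mathrm itT}\mid\mathcal G]-e^{\mathrm it\mathbb E[T\mid\mathcal G]-t^2w(g)/2}\big|.$$
If $\mathcal G^-\subset\mathcal G\subset\mathcal G^+$, the tower property and orthogonality give
$$\mathrm{err}(\mathcal G)\le\mathrm{err}(\mathcal G^+)+|t|\big(\mathbb E\operatorname{Var}(T\mid\mathcal G^-)-\mathbb E\operatorname{Var}(T\mid\mathcal G^+)\big)^{1/2}.\tag{5}$$

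*Case $\gamma>0$.* Take $\mathcal G=\mathcal F_{n,p}$. Take $\mathcal G^\pm=\mathcal F_{N,P}$, with $(\alpha,\gamma')$ uniform on $(1,\gamma)\pm[\delta,2\delta]\times[-2\delta,-\delta]$, and average (5). We have $\|T-T_P/\sqrt\gamma\|_{L^2}=O(\sqrt\delta)+o(1)$. Since $\lambda_\star$ is the unique minimizer, $w_{\alpha,\gamma'}\to w(g)$ as $\delta\to0$. By Proposition A.1 and uniform integrability, the right side of (5) vanishes as $n\to\infty$ and then $\delta\to0$.

*Case $\gamma=0$.* With probability tending to one, the spectrum of $X^\top X$ lies in $[1-\delta,1+\delta]$. Condition on such an $X$. The sufficient statistic $\hat\beta$ then lies in a Markov chain
$$\beta^\star\to R^+\to\hat\beta\to R^-,\qquad R^\pm\mid\beta^\star\sim N\big(\beta^\star,(1\pm\delta)^{-1}I_p\big).$$
The posteriors given $R^\pm$ are products, so Lyapunov's CLT and the law of large numbers apply to them. Use (5) with $\sigma(R^-)\subset\sigma(\hat\beta,R^-)\subset\sigma(R^+,\hat\beta,R^-)$, and let $\delta\to0$. ∎

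The argument for $\gamma=0$ applies unchanged to priors $\mu_{\theta_p}$ and functions $g=\nabla\ell(\theta_p;\cdot)$ with $\theta_p\to\theta_0$.

### A.2 Proof of Theorem 3.4

Write $T=T(\theta_0)$, $I=I(\theta_0)$ and $w=w(s)=I-\mathcal V$. Since $T$ is independent of $X$,
$$\mathcal I_p/p=I-\mathbb E[\operatorname{Var}(T\mid X,y)\mid X]\to\mathcal V .$$
Theorem 4.1 also gives $\mathbb Ee^{\mathrm ia^\top T}=\mathbb E[e^{\mathrm ia^\top\Delta}\mid X]\,e^{-a^\top wa/2}+o_P(1)$. As $T\xrightarrow{d}N(0,I)$, the limit of $\Delta$ follows.

The likelihood ratio $L$ of $\mu_{\theta_0+h/\sqrt p}^{\otimes p}$ to $\mu_{\theta_0}^{\otimes p}$ satisfies $\log L=h^\top T-\frac12h^\top Ih+o_P(1)$. Both $L$ and its weak limit have mean one, so $L$ is uniformly integrable. The marginal likelihood ratio is $\mathbb E[L\mid X,y]$. Applying Theorem 4.1 to $\min(L,K)$ and letting $K\to\infty$ gives
$$\mathbb E[L\mid X,y]=\exp\big(h^\top\Delta+\tfrac12h^\top wh-\tfrac12h^\top Ih\big)+o_P(1).\qquad∎$$

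### A.3 Proof of Theorem 3.2

**Lemma A.2.** *For a suitable finite $\Omega$ and every $q$, $\sup_{\theta\in\Theta}\mathbb E_\theta\|\sqrt p(\vartheta-\theta)\|^q=O(1)$.*

Fix $q>\max(k,2)$. Put $\theta_h=\theta_0+h/\sqrt p$ and $Y(h)=(\mathcal L(\theta_h)/\mathcal L(\theta_0))^{1/q}$, so that $\nabla Y=Y\Delta(\theta_h)/q$. All moments of $\Delta(\theta)$ under $\mathbb P_\theta$ are bounded uniformly, by Jensen's and Rosenthal's inequalities. For any event $E$ determined by the data, a change of measure gives
$$\mathbb E_{\theta_0}\big[1_E\big(Y(h)^q+\|\nabla Y(h)\|^q\big)\big]\lesssim\mathbb P_{\theta_h}(E)^{1/2}.\tag{6}$$

Take $E=\{\sqrt p\|\vartheta-\theta_0\|\le L\}$. For $\|h\|\ge2L$, Lemma A.2 bounds the right side by $C\|h\|^{-k-1}$. The domains $\sqrt p(\Theta-\theta_0)$ satisfy a uniform cone condition. Morrey's inequality therefore bounds $Y(h)^q$ by a constant times the integral of $Y^q+\|\nabla Y\|^q$ over the points of the domain within distance one of $h$. Hence
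$$\mathbb E\Big[1_E\sup_{\|h\|\ge2L+1}Y(h)^q\Big]\lesssim1/L .$$
Since $Y(0)=1$ and $\mathbb P(E^c)\lesssim 1/L$, the maximizer is tight.

With $E$ the whole space, (6) and Morrey's inequality make $Y$ stochastically equicontinuous on balls. The expansion in Theorem 3.4 thus holds uniformly on balls, and the maximizer is $\mathcal V^{-1}\Delta+o_P(1)$. ∎

### A.4 Proof of Theorem 3.3

Let $\theta_p=\theta_0+h_p/\sqrt p$ be deterministic, with $h_p\to h$. We claim that, under $\mathbb P_{\theta_p}$,
$$T(\theta_p)-U(\theta_p)\ \big|\ U(\theta_p)\ \xrightarrow{d}N(0,w'),\tag{7}$$
with $w'=w$ for $U^{\sf LS}$ and $w'=w_t\to w$ for $U_t$. The second case is the following lemma.

**Lemma A.3.** *Under Assumption 3.4, for all large $t$, (7) holds for $U_t$ with a matrix $w_t$ that does not depend on $(h_p)$. Moreover $w_t\to w$.*

For $U=U^{\sf LS}$, condition on designs with $\|X^\top X-I_p\|\to0$. Let $V_i$ be the covariance of the $i$th summand, so that $p^{-1}\sum_iV_i\to\mathcal V$. The summands are centered, and $\hat\beta_i$ is independent of $\beta_j^\star$ for $j\ne i$. Hence
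$$\mathbb E[U\Delta(\theta_p)^\top]=\mathbb E[UT(\theta_p)^\top]=p^{-1}\sum_iV_i .$$
Let $\mathsf R$ be the correlation matrix of $\hat\beta-\beta^\star$. Its Hadamard powers have norm at most $\|\mathsf R\|\to1$. A Hermite expansion given $\beta^\star$ therefore yields $\operatorname{Var}U\preceq\|\mathsf R\|\,p^{-1}\sum_iV_i$. By Section A.1, $\operatorname{Var}\Delta(\theta_p)\to\mathcal V$. Thus $\mathbb E\|U-\Delta(\theta_p)\|^2\to0$, and (7) follows from Section A.1.

Now assume (7). Since $T(\theta_p)\xrightarrow{d}N(0,I)$, the pair $(U,T(\theta_p)-U)$ converges to $N(0,I-w')\otimes N(0,w')$. Taylor expansion gives $T(\theta_p)=T-Ih+o_P(1)$. The complete-data log-likelihood ratio of $\theta_0$ to $\theta_p$ is $-h^\top T(\theta_p)-\frac12h^\top Ih+o_P(1)$. Le Cam's third lemma shows that, under $\mathbb P_{\theta_0}$,
$$T-U(\theta_p)\xrightarrow{d}N\big((I-w')h,\ w'\big).$$
By Theorem 4.1, $T-\Delta$ is asymptotically $N(0,w)$ and independent of the data. Dividing characteristic functions gives
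$$\Delta-U(\theta_p)\xrightarrow{d}N\big((I-w')h,\ w'-w\big).$$

So $U(\theta_p)-\Delta+\mathcal Vh_p\to0$ in probability, where in case (b) we let $t\to\infty$ after $p\to\infty$. On $\{\sqrt p\|\vartheta-\theta_0\|\le L\}$ the pilot takes a number of values bounded in terms of $L$ alone. A union bound lets us substitute $\theta_p=\vartheta$. The plug-in matrices converge to $\mathcal V$ in the same sense, because $1/b_t$ increases to the smallest fixed point. Both estimators therefore have the expansion of Theorem 3.2. ∎

## B Proof of Proposition A.1

We write $\gamma$ for $\gamma'$, and expectations include $(\alpha,\gamma)$. Let $\lambda$ minimize $\gamma\int_0^\lambda\operatorname{mmse}+\lambda-\alpha\log\lambda$, and put
$$b=1+\gamma\operatorname{mmse}(\lambda)=\alpha/\lambda,\qquad \tau=\alpha-\lambda .$$

Let $\langle\cdot\rangle$ denote the posterior mean in the system $(N,P)$, and put $e=y-X\beta$. Write $\bar Y=\langle Y\rangle$ and $\tilde Y=Y-\bar Y$, and let $\mathsf C$ be the posterior covariance of $\beta$. By Bayes' rule, $(X,y,\beta,e)$ has the same law as $(X,y,\beta^\star,\varepsilon)$. The labels $r$ and $c$ refer to the systems $(N-1,P)$ and $(N,P-1)$, for which all estimates below also hold.

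Call a sequence *tame* if it is asymptotically bounded in every $L^q$, and *controlled* if this holds for every $q<2$. A tame sequence times a controlled one is controlled. If either factor is $o_P(1)$, the product tends to zero in $L^1$. The norm $\|X\|$ is tame. So are all posterior moments of $\beta_i$, $e_j$, $n^{-1/2}(\|\beta\|^2-P\,\mathbb EB^2)$ and $n^{-1/2}(\|e\|^2-N)$.

With $T=n^{-1/2}\sum_{i\le P}g(\beta_i)$ and $F=e^{\mathrm itT}$, define
$$A=\langle T\tilde F\rangle,\quad Q=\frac{\langle\|\tilde\beta\|^2\tilde F\rangle}{\sqrt n},\quad Q_1=\frac{\langle\|\tilde e\|^2\tilde F\rangle}{\sqrt n},\quad Q_2=\frac{\langle(\bar e\cdot e)\tilde F\rangle}{\sqrt n},\quad \xi=\langle\beta\tilde F\rangle .$$
We shall derive four linear relations for $A,Q,Q_1,Q_2$.

### B.1 A priori bounds

**Lemma B.1.**

*(a) The variables $d=\sqrt n(\bar F-\langle F\rangle_r)$ and $\delta(\beta_P^\star)$ are bounded in $L^2$, where $\delta(u)=\sqrt n(\langle F\mid\beta_P=u\rangle-\bar F)$. Both $A$ and $\bar F$ differ from their $r$ and $c$ versions by $o_P(1)$. Deleting $j=o(n)$ rows changes $\bar\beta$ by $O_P(\sqrt j)$ in norm.*

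*(b) The variables $\|\xi\|,Q,Q_1,Q_2$ are controlled, and $\|\mathsf C\|_F^2=O_P(n)$.*

*(c) The posterior variances of $\bar e\cdot e$ and $\|\tilde e\|^2$ are $O_P(n^{5/4})$.*

*Proof.* (a) The indices $N,P$ are independent and take each value with probability $O(1/n)$. By orthogonality of martingale increments, for any random vector $Y$ not depending on $(N,P)$,
$$\mathbb E\big\|\mathbb E[Y\mid\mathcal F_{N,P}]-\mathbb E[Y\mid\mathcal F_{N-1,P}]\big\|^2+\mathbb E\big\|\mathbb E[Y\mid\mathcal F_{N,P-1}]-\mathbb E[Y\mid\mathcal F_{N,P}]\big\|^2\lesssim\frac{\mathbb E\|Y\|^2}n.\tag{8}$$
Apply this to $T$, $F$, $TF$ and $\beta^\star$, formed with the largest possible number of columns. The coordinates beyond $P$ are known, so they contribute only known shifts and phases.

(b) Let $Y$ be a function of $\beta$, let $a=\langle\beta\tilde Y\rangle$, and let $a^\dagger$ be its complex conjugate. For a new observation $(x,y')$, put $H=(x\cdot a^\dagger)(y'-x\cdot\bar\beta)$. Given the old data,
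$$\mathbb E[H\tilde Y(\beta^\star)]=\|a\|^2/n,\qquad \mathbb E|H|^2\lesssim\hat b\,\|a\|^2/n,\qquad \hat b:=1+\operatorname{tr}\mathsf C/n .$$
By Cauchy–Schwarz, the new observation changes $\bar Y$ by at least a constant times $\|a\|^2/(n\hat b)$ in conditional mean square. Take $Y=F$, and then $Y=\beta_i$ summed over $i$. Then (8) gives
$$\mathbb E[\|\xi\|^2/\hat b]\lesssim1,\qquad \mathbb E[\|\mathsf C\|_F^2/\hat b]\lesssim n,$$
and $\hat b$ is tame. The remaining claims follow from
$$Q=\frac{\langle\|\beta\|^2\tilde F\rangle-2\bar\beta\cdot\xi}{\sqrt n},\qquad Q_2=-\frac{\bar e\cdot X\xi}{\sqrt n},\qquad Q_1=\frac{\langle\|e\|^2\tilde F\rangle}{\sqrt n}-2Q_2 .$$

(c) The posterior variance of $\bar e\cdot e$ is $u^\top\mathsf Cu$, where $u=X^\top\bar e$. Let $u'$ and $\bar\beta'$ be computed without the last $j=\lceil n^{3/4}\rceil$ rows $(X_*,y_*)$. Then
$$u-u'=X^\top X(\bar\beta'-\bar\beta)+X_*^\top(y_*-X_*\bar\beta')$$
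has squared norm $O_P(j)$. By (b), $(u-u')^\top\mathsf C(u-u')=O_P(j\sqrt n)$.

The statistic $(n/j)\,y_*^\top X_*u'$ estimates $u'\cdot\beta^\star$ without bias given $\beta^\star$ and the other rows. Its mean squared error is $O(n^2/j)$. Hence $\mathbb E[u'^\top\mathsf Cu']=O(n^2/j)$, and both bounds are of order $n^{5/4}$. Finally, $\|\tilde e\|^2=\|e\|^2-2\bar e\cdot e+\|\bar e\|^2$. ∎

### B.2 Leading-order limits

We use one result from [1, Section 2.2 and Theorem 2]. Suppose the prior is non-degenerate with all moments finite, the design has i.i.d. standardized entries with finite third moment, and $N/P$ converges. If the replica-symmetric formula has a unique optimizer, then $|\beta\cdot\beta^\star|/P$ converges in probability to that optimizer. For the linear model in our scaling, this says that for almost every $(\alpha,\gamma)$,
$$|\beta\cdot\beta^\star|/P\xrightarrow{P}\mathbb EB^2-\operatorname{mmse}(\lambda).$$
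The rounding of $P$ perturbs their noise variance by $O(1/n)$, which is negligible in total variation.

By Lemma B.1(b), $\bar\beta\cdot\tilde\beta=o_P(n)$. For two independent posterior draws, $\tilde\beta^1\cdot\tilde\beta^2$ and $\tilde e^1\cdot\tilde e^2$ are also $o_P(n)$. It follows that $\|\tilde\beta\|^2/n\to b-1$.

We also use the following *projection fact*. Let $f$ be $\beta$ or $e$, suppose $\|\tilde f\|^2/n\to a$, and let $x$ be an independent row or column. Then the posterior law of $x\cdot\tilde f$ tends weakly to $N(0,a)$, in probability. To see this, compute the first two moments of $\langle e^{\mathrm i\omega x\cdot\tilde f}\rangle$ over $x$ by Lindeberg's CLT, using $\|\tilde f\|_\infty=o_P(\sqrt n)$.

**Rows.** Let $x$ be the last row and $\zeta=y_N-x\cdot\bar\beta^r$. The posterior is $\langle\cdot\rangle_r$ reweighted by $e^{-(\zeta-x\cdot\tilde\beta)^2/2}$. The projection fact gives
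$$\bar e_N=\zeta/b+o_P(1).\tag{9}$$
Given $\beta^\star$ and the system $r$, the pair $(\varepsilon_N,\zeta-\varepsilon_N)$ is asymptotically $N(0,1)\otimes N(0,b-1)$.

For a polynomial $K$, let $K_\infty$ be the mean of $K(\varepsilon_N,\zeta/b)$ under this limit. Put $Y=N^{-1}\sum_jK(\varepsilon_j,\bar e_j)-K_\infty$. Lemma B.1(a) gives $Y-Y^r=o_P(1)$. By exchangeability and (9),
$$\mathbb EY^2=\mathbb E\big[(K(\varepsilon_N,\bar e_N)-K_\infty)Y^r\big]+o(1)\to0 .$$
Consequently,
$$N^{-1}\sum_jK(e_j,\bar e_j)\to K_\infty\ \text{ in }L^2,\qquad \|\bar e\|^2/n\to\lambda,\qquad \|\tilde e\|^2/n\to\tau .\tag{10}$$

**Columns.** Now let $x$ be the last column, $B=\beta_P^\star$, $h=x\cdot\bar e^c$ and $z=u-B$. The posterior law $\pi$ of $\beta_P$ is proportional to $\mathcal Z(u)\mu(du)$, where
$$\mathcal Z(u)=G(z)\,e^{zh-z^2\|x\|^2/2},\qquad G(z)=\langle e^{zx\cdot\tilde e}\rangle_c\ge1 .$$
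Sub-Gaussianity of $x$ and the Gaussian law of $e$ make $G(z)$ and $\mathcal Z(u)^{\pm1}$ tame for bounded $u,B$. By (10) and the projection fact, $G(z)\to e^{\tau z^2/2}$ locally uniformly. Also $\|x\|^2\to\alpha$, and $h$ is asymptotically $N(0,\lambda)$ given $B$ and the system $c$.

Let $\pi_0\propto e^{zh-\lambda z^2/2}\mu(du)$. This is the scalar posterior given $R=B+h/\lambda$. The moments of $\pi$ and $\pi_0$ are tight. Hence, in probability,
$$d\pi/d\pi_0\to1\ \text{ locally uniformly},\qquad \int f\,d\pi-\int f\,d\pi_0\to0\tag{11}$$
for polynomially bounded $f$.

**Lemma B.2.** *Let $x$ be an independent column, $\chi\in C_c^\infty(\mathbb R)$ and $H\sim N(0,\lambda)$. Uniformly for $z$ and $\chi$ in bounded sets,*
$$\sqrt n\,\mathbb E_x\big[\chi(x\cdot\bar e)\langle\tilde Fe^{zx\cdot\tilde e}\rangle\big]=e^{\tau z^2/2}\Big(\frac{z^2}2\,\mathbb E\chi(H)\,Q_1+z\,\mathbb E\chi'(H)\,Q_2\Big)+o_P(1).$$

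*Proof.* Write $\chi(h)=\int\hat\chi(\omega)e^{\mathrm i\omega h}d\omega$. Put $a=z\tilde e+\mathrm i\omega\bar e$ and $\Gamma_l=n^{-1}\sum_ja_j^l$. We have $|\mathbb E_xe^{x\cdot a}|\le e^{Cz^2\|\tilde e\|^2/n}$. At a cost smaller than any power of $n$, we may therefore restrict to
$$|\omega|,\ \|\tilde e\|_\infty,\ \|\bar e\|_\infty\le n^{1/100},\qquad \|\tilde e\|^2\le Cn .$$
On this set, with $\kappa_3$ the third cumulant of the design law, the cumulant expansion gives
$$\mathbb E_xe^{x\cdot a}=e^{\Gamma_2/2}\Big(1+\frac{\kappa_3\Gamma_3}{6\sqrt n}\Big)+O(n^{-3/4}).$$

By (10), $e^{\Gamma_2/2}\Gamma_3$ concentrates at a constant, with an error polynomial in $\omega$. Since $\langle\tilde F\rangle=0$, this term contributes $o_P(1)$.

Expand $e^{\Gamma_2/2}$ about $\langle\Gamma_2\rangle=\tau z^2-\lambda\omega^2+o_P(1+\omega^2)$. The constant term vanishes against $\tilde F$. By Lemma B.1(c), the remainder contributes $\sqrt n\,O_P(n^{-3/4})(1+\omega^2)$. The linear term is determined by
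$$\tfrac12\sqrt n\,\langle\Gamma_2\tilde F\rangle=\tfrac12z^2Q_1+\mathrm iz\omega Q_2 .$$
Integrating against $\hat\chi$ proves the claim. ∎

### B.3 The cavity equations

A *weight* $W$ is a linear combination of the complex conjugates of $A$ and $\bar F$, whose coefficients are bounded measurable functions of $(\alpha,\gamma)$. Write $Y\simeq Y'$ if $\mathbb E[W(Y-Y')]\to0$ for every weight.

Weights are tame. By Lemma B.1(a), $W$ may be replaced by $W^r$ or $W^c$ when it multiplies a controlled sequence. Moreover,
$$Q^r\simeq Q,\qquad Q_1^c\simeq Q_1,\qquad Q_2^c\simeq Q_2 .$$
Indeed, after this replacement, deleting a row or column only translates the integration variable $(\alpha,\gamma)$ by $1/n$. The integrand is bounded in $L^{3/2}$, and translation acts continuously on the coefficients in $L^3$.

**Step 1: $Q_1+Q_2\simeq0$.** For a function $Y$ of $\beta$, we have $\nabla_y\bar Y=-\langle e\tilde Y\rangle$. Let $f=\langle e\tilde F\rangle=-X\xi$. Then $\operatorname{div}_yf=-\sqrt nQ_1$. Integrate $\mathbb E[W\varepsilon\cdot f]$ by parts and use $\mathbb E[\varepsilon\mid X,y]=\bar e$ to get
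$$\mathbb E[W(Q_1+Q_2)]=n^{-1/2}\,\mathbb E[\nabla_yW\cdot f].$$
Here $\|f\|$ is controlled, and $\|\nabla_yW\|$ is at most a tame multiple of $\|\mathsf C\|^{1/2}$. Since $\|\mathsf C\|/n$ is tame and $o_P(1)$, the right side tends to zero.

**Step 2: $Q_2\simeq-\lambda^2Q/\alpha$.** Put $d_1=\sqrt n\langle e_N\tilde F\rangle=-\partial d/\partial y_N$. It equals $-\sqrt n(X\xi)_N$, so it is controlled by exchangeability. Exchangeability and (9) give
$$Q_2\simeq\alpha\,\bar e_Nd_1\simeq(\alpha/b)\,\zeta d_1 .$$
The weight $W^r$ does not depend on $\varepsilon_N$. Integrating by parts in $\varepsilon_N$ and conditioning on the data,
$$\zeta d_1\simeq-(\bar e_N\zeta-1)d\simeq-(\zeta^2/b-1)d .$$
Given $\beta^\star$ and the system $r$, the mean of $\zeta^2$ is $1+\|\beta^\star-\bar\beta^r\|^2/n$. Since $d/\sqrt n$ is the conditional mean of $F(\beta^\star)-\langle F\rangle_r$ given the data,
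$$\mathbb E[W^r(\zeta^2/b-1)d]=\mathbb E[W^rQ^r/b].$$
Thus $Q_2\simeq-\alpha Q/b^2$, as claimed.

**Step 3: the column equation.** Let $f(u)$ be $g(u)$ or $(u-\bar\beta_P)^2$. Let $f_0$ be, respectively, $g(u)$ or $(u-\int u'\pi_0(du'))^2$. We claim that
$$\sqrt n\,\langle f(\beta_P)\tilde F\rangle\simeq\mathrm it\,[f_0,g]\,\bar F+\frac{[f_0,Z^2]}{2\lambda}\,Q_1 .\tag{12}$$

Write $\tilde f=f-\int f\,d\pi$ and $\tilde f_0=f_0-\int f_0\,d\pi_0$. Put $D(u)=\sqrt n\,\langle\tilde Fe^{zx\cdot\tilde e}\rangle_c/G(z)$. Then
$$\langle F\mid\beta_P=u\rangle=e^{\mathrm itg(u)/\sqrt n}\big(\langle F\rangle_c+D(u)/\sqrt n\big),\qquad D(B)=0,$$
and so $|D(u)|\le|\delta(u)|+|\delta(B)|+C$. In particular $\mathbb E\int|D|^2d\pi=O(1)$. The left side of (12) equals $\int\tilde f\,\delta\,d\pi$. It is therefore equivalent to
$$\mathrm it\,\langle F\rangle_c\int\tilde fg\,d\pi+\int\tilde fD\,d\pi .$$
By (11) and the limit law of $h$, the first term is $\simeq\mathrm it[f_0,g]\bar F$.

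In the second term, insert the cutoff $1\{|u|,|B|\le L\}\,\psi(h/L)$. Here $\psi$ is smooth, compactly supported and equal to one near zero. By Hölder's inequality, the error vanishes as $L\to\infty$, uniformly in large $n$.

Next, $\mathcal Z(u)$ is the likelihood ratio of the data under $\beta_P^\star=u$ against $\beta_P^\star=B$. Hence
$$\mathbb E\int\mathcal Z(u)|\delta(u)|^2\mu(du)=\mathbb E|\delta(B)|^2=O(1).$$
On the cutoff region $1/\mathcal Z(u)$ is tame, so $D$ and $GD$ are controlled under $\mathbb P\otimes\mu$. The density $d\pi/d\mu$ is tame there too, since $\int\mathcal Z\,d\mu\ge\int_{|u|\le L}\mathcal Z\,d\mu$. By (11), we may therefore replace
$$\tilde f\,\frac{d\pi}{d\mu}\,D\qquad\text{by}\qquad\tilde f_0\,\frac{d\pi_0}{d\mu}\,e^{-\tau z^2/2}\,\sqrt n\,\langle\tilde Fe^{zx\cdot\tilde e}\rangle_c .$$

Replace $W$ by $W^c$ and integrate over $x$. Apply Lemma B.2 to the system $c$, with $\chi(h)=\psi(h/L)\tilde f_0\,d\pi_0/d\mu$. Both sides of that lemma are controlled, so its error vanishes in expectation. Use $\mathbb E\chi'(H)=\mathbb E[\chi(H)H]/\lambda$ and let $L\to\infty$. This gives
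$$\int\tilde fD\,d\pi\simeq\tfrac12\,\mathbb E[\tilde f_0(u)z^2]\,Q_1+\lambda^{-1}\,\mathbb E[\tilde f_0(u)zH]\,Q_2,$$
where $R=B+H/\lambda$, and $u,B$ are conditionally i.i.d. given $R$.

Put $Z=\sqrt\lambda(R-B)$ and $Z'=\sqrt\lambda(R-u)$. Then $z=(Z-Z')/\sqrt\lambda$ and $H=\sqrt\lambda Z$. The coefficients of $Q_1$ and $Q_2$ are thus $[f_0,\tilde Z^2]/(2\lambda)$ and $-[f_0,M\tilde Z]/\lambda$. Step 1 and the identity $Z^2=\tilde Z^2+2M\tilde Z+M^2$ now give (12).

**Step 4: conclusion.** Write $\rho=\rho(g)$. Exchangeability, (12), Steps 1–2 and the scalar identities (13) below give
$$A\simeq\gamma\Big(\mathrm it[g,g]\bar F-\frac{\rho\,Q_1}{2\lambda}\Big),\qquad Q\simeq\frac\gamma\lambda\Big(\mathrm it\rho\bar F+\frac{\Lambda Q_1}{2\lambda}\Big),\qquad Q_1\simeq\frac{\lambda^2}\alpha Q .$$
By Lemma 3.1, $2-(\gamma/\alpha)\Lambda\ge1/b$, which is bounded below. Solving the system gives $A\simeq\mathrm it\gamma w_{\alpha,\gamma}\bar F$.

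Take $W$ to be the conjugate of $A-\mathrm it\gamma w_{\alpha,\gamma}\bar F$. This difference then tends to zero in $L^2$. For $\phi(t)=\langle e^{\mathrm it\tilde T}\rangle$, this says that $\mathbb E|\phi'(t)+t\gamma w_{\alpha,\gamma}\phi(t)|\to0$. The expectation is locally bounded in $t$. Integrating the differential equation from $\phi(0)=1$ proves the proposition. ∎

## C Proof of technical lemmas

### C.1 Scalar identities and proof of Lemma 3.1

We first show that
$$\begin{gathered}[g,Z^2]=-\rho(g),\qquad[\tilde Z^2,Z^2]=\Lambda,\\ [\tilde Z^2,\tilde Z^2]=\mathbb E[3v^2+vM^2-v],\qquad[\tilde Z^2,M\tilde Z]=\mathbb E[v-v^2-vM^2].\end{gathered}\tag{13}$$
Rescale to $\lambda=1$. Posterior moments grow at most polynomially in $R$. Stein's identity gives $\mathbb Ef'(R)=\mathbb E[fM]$ and $\mathbb Ef''(R)=\mathbb E[f\,(Z^2-1)]$.

For $f(R)=\mathbb E[g\mid R]$ we have $f''=\operatorname{Cov}(g,\tilde Z^2\mid R)$. Since $B$ and $Z$ are independent, $[g,Z^2]=-\mathbb E[f\,(Z^2-1)]=-\rho(g)$.

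Next, $v'=-\mathbb E[\tilde Z^3\mid R]$ and $v''=\mathbb E[\tilde Z^4\mid R]-3v^2$. Hence $[\tilde Z^2,\tilde Z^2]=\mathbb E[v''+2v^2]$ and $[\tilde Z^2,M\tilde Z]=-\mathbb Ev''$. Also $\mathbb Ev''=\mathbb E[v(v+M^2-1)]$. This gives the last two identities, and they imply the second.

For Lemma 3.1, note that $\Phi\to\infty$ at both ends of $(0,\infty)$. It has strictly increasing differences in $(\gamma,\lambda)$. The intervals spanned by its minimizers for different $\gamma$ thus have disjoint interiors, so only countably many are non-degenerate. At $\gamma=0$ it is strictly convex.

The equation $\Phi'=0$ reads $\gamma\mathbb Ev=1-\sigma^2\lambda$. Since $\operatorname{mmse}'=-\mathbb Ev^2/\lambda^2$ [9], the condition $\Phi''\ge0$ reads $\gamma\mathbb Ev^2\le1$. Together these give the last bound in (4). Finally, Gaussian convolution is injective on finite signed measures. So $I(\theta_0)\succ0$ implies $\operatorname{Var}(\mathbb E[s\mid R])\succ0$. ∎

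### C.2 Proof of Lemma A.2

Let $\varphi_\theta(\omega)=\mathbb E_\theta e^{\mathrm i\omega B}$, which is $C^1$ in $\theta$. For some finite $\Omega\subset\mathbb Q$,
$$\max_{\omega\in\Omega}|\varphi_\theta(\omega)-\varphi_{\theta'}(\omega)|\gtrsim\|\theta-\theta'\| .$$
Otherwise compactness gives either $\varphi_\theta\equiv\varphi_{\theta'}$ with $\theta\ne\theta'$, or $\mathbb E_\theta[a^\top\nabla\ell\,e^{\mathrm i\omega B}]\equiv0$ with $\|a\|=1$. Both contradict Assumption 3.2. Every $\theta$ is within $O(p^{-1/2})$ of the grid. It thus suffices to prove $\|\hat\varphi(\omega)-\varphi_\theta(\omega)\|_{L^q}\lesssim p^{-1/2}$ uniformly in $\theta$.

Let $f=\sum_ie^{\mathrm i\omega(X^\top y)_i}$. Given $\beta^\star$, the vector $X^\top y=\sum_jx_jy_j$ is a sum of i.i.d. terms. Deleting the $j$th term changes $f$ by at most
$$|\omega y_j|\,|x_j\cdot a|+\omega^2y_j^2\|x_j\|^2,$$
where $a$ has unimodular entries and is independent of $x_j$. This has $L^q$ norm $O(\sqrt{p/n})$. Burkholder's inequality gives $\|f-\mathbb E[f\mid\beta^\star]\|_{L^q}\lesssim\sqrt p$.

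Expand the characteristic function of $X_{1i}y_1$ to second order and take its $n$th power. This gives, in $L^q$,
$$\mathbb E[e^{\mathrm i\omega(X^\top y)_i}\mid\beta^\star]=e^{\mathrm i\omega\beta_i^\star-\omega^2(\sigma^2+\|\beta^\star\|^2/n)/2}+O(n^{-1/2}).$$
Both $\sigma^2+\|\beta^\star\|^2/n$ and the bounded statistic $\hat\tau^2$ are within $O(n^{-1/2})$ of $\sigma^2+\frac pn\mathbb E_\theta B^2$ in $L^q$. Averaging over $i$ completes the proof. ∎

### C.3 Proof of Lemma A.3

We work under $\mathbb P_{\theta_p}$, normalized as in Definition 2.3(b). The $b_j$ decrease strictly and exceed one. Bounded posterior variance makes the $\eta_j$ Lipschitz. It also makes the scalar posteriors uniformly sub-Gaussian, so the posterior variance is Lipschitz too. For vectors, $O_P(1)$ refers to the Euclidean norm.

**Step 1: coupling.** We construct Gaussian arrays $(\xi^j)_{j\le t}$ and $(\zeta^j)_{j\le t}$, independent of $(\beta^\star,\varepsilon)$ and i.i.d. across coordinates. Their covariances are $b_{j\vee l}$ and $b_{j\vee l}-1$, respectively, and
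$$r^j=\beta^\star+\xi^j+O_P(1),\qquad z^j=\varepsilon+\zeta^j+O_P(1).\tag{14}$$

Put $u^j=\beta^\star-m^j$ and $o_j=(b_{j+1}-1)/b_j$; terms with negative index are zero. Then
$$z^j=\varepsilon+Xu^j+o_{j-1}z^{j-1},\qquad r^j-\beta^\star=X^\top z^j-u^j .$$
We argue by induction. For the iterates already coupled, the following hold up to $O_P(n^{-1/2})$:
$$\frac{u^l\cdot u^j}n=b_{l\vee j}-1,\qquad\frac{z^l\cdot z^j}n=b_{l\vee j},\qquad\frac{\varepsilon\cdot z^j}n=1,\qquad\frac{(r^l-\beta^\star)\cdot u^j}n=-o_{j-1}b_{l\vee(j-1)} .$$
The limiting Gram matrices are nonsingular.

The residual of $u^j$ on the earlier $u^l$ is $u^\perp=u^j-cu^{j-1}+O_P(1)$, with $c=(b_j-1)/(b_{j-1}-1)$. For $l<j$ we have $z^l\cdot Xu^\perp=(r^l-\beta^\star)\cdot u^\perp$. The projection of $Xu^\perp$ on the earlier $z^l$ is therefore $-o_{j-1}z^{j-1}+c\,o_{j-2}z^{j-2}+O_P(1)$. By Gaussian conditioning, the rest of $Xu^\perp$ is $\|u^\perp\|G/\sqrt n+O_P(1)$, for a new standard Gaussian vector $G$. Hence
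$$z^j-\varepsilon=c(z^{j-1}-\varepsilon)+\sqrt{(1-c)(b_j-1)}\,G+O_P(1).$$

Likewise, the residual of $z^j$ is $z^\perp=z^j-c'z^{j-1}+O_P(1)$, with $c'=b_j/b_{j-1}$. For $l\le j$ we have $u^l\cdot X^\top z^\perp=(z^l-\varepsilon)\cdot z^\perp$. So $X^\top z^\perp$ projects on $u^0,\dots,u^j$ as $u^j-c'u^{j-1}+O_P(1)$, and
$$r^j-\beta^\star=c'(r^{j-1}-\beta^\star)+\sqrt{(1-c')b_j}\,G'+O_P(1).$$
At $j=0$, take $c=c'=0$. These two recursions define $\zeta^j$ and $\xi^j$ and prove (14).

**Step 2: the posterior given the iterates.** Let $\mathcal G$ be generated by $y$ and the vectors $Xm^j$, $X^\top z^j$ for $j\le t$. Let $P_m,P_z$ be the projections on the spans in Definition 2.3(b).

Consider a reference law under which $X,y,\beta$ are independent. Under it, $P_z^\perp XP_m^\perp$ remains Gaussian given $\mathcal G$. The vectors $y$ and $Xm^j$ lie in the range of $P_z$. Integrating the likelihood over this Gaussian block shows that the true law of $\beta^\star$ given $\mathcal G$ is proportional to
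$$\big(1+\|P_m^\perp\beta\|^2/n\big)^{-(n-t-1)/2}\,e^{-\|P_z(y-X\beta)\|^2/2}\,\mu_{\theta_p}^{\otimes p}(d\beta).$$
Write $S=(S_0,S_1,S_2)$. Then
$$1+\|P_m^\perp\beta\|^2/n=b_t\big(1+\sqrt{2/n}\,S_0-\|S_1\|^2/n\big).$$
Expand the logarithm and use $r^t=m^t+X^\top z^t$. The density with respect to $\Pi$ is then proportional to $\exp(\frac12S^\top JS+o(1))$, uniformly on bounded sets of $S$.

By (14), both $S(\beta^\star)$ and $\bar S$ are $O_P(1)$. Also by (14), $\Sigma$ converges and Lyapunov's condition holds under $\Pi$. So $(T,S)$ is asymptotically Gaussian under $\Pi$, and the posterior is concentrated on bounded sets of $S$.

Step 3 shows that, for large $t$, the tilt $e^{S^\top JS/2}$ is integrable under the limiting Gaussian. Tilting on $\{\|S\|\le L\}$ and letting $L\to\infty$ gives
$$T(\theta_p)-U_t\mid\mathcal G\xrightarrow{d}N(0,w_t),\qquad w_t=\lim\big(\Sigma_{TT}+\Sigma_{TS}(J-\Sigma_{SS})^{-1}\Sigma_{ST}\big).$$

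**Step 3: the limit of $w_t$.** By polarization, take the score to be a scalar function $g$. Pass to the limit $p=\infty$. Let $R_j=B+\xi_j$, $m_0=0$, $m_{j+1}=\mathbb E[B\mid R_j]$ and $V=\operatorname{Var}(B\mid R_t)$. Extend $[\cdot,\cdot]$ by conditioning on $(R_0,\dots,R_t)$, and let $|\!|\!|\cdot|\!|\!|$ be its norm.

For $j<t$, put
$$\phi_j=\frac{m_{j+1}-m_j}{\|m_{j+1}-m_j\|_{L^2}},\qquad G_j=\frac{R_j-R_{j+1}}{\sqrt{b_j-b_{j+1}}}.$$
The $\phi_j$ are orthonormal in $L^2$. The $G_j$ are i.i.d. standard normal and independent of $(B,R_t)$.

Use the asymptotically orthogonal bases $(m^{j+1}-m^j)_{j<t}$ and $((z^j-z^{j+1})_{j<t},z^t)$. Note that $b_j-b_{j+1}=\gamma\|m_{j+1}-m_j\|_{L^2}^2$. Up to signs, $\Sigma_{SS}$ then converges to the Gram matrix of
$$q=\sqrt{\gamma/2}\,\frac{(B-m_t)^2}{b_t},\qquad\frac{\phi_jB}{\sqrt{b_t}},\qquad(\phi_j+\sqrt\gamma G_j)B,\qquad q'=\sqrt{\gamma/b_t}\,(R_t-m_t)B .$$
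Define the operators $\mathsf A=\mathsf A_0-q\otimes q+q'\otimes q'$ and
$$\mathsf A_0=\mathrm{Id}-\frac1{b_t}\sum_j(\phi_jB)^{\otimes2}+\sum_j\big((\phi_j+\sqrt\gamma G_j)B\big)^{\otimes2}.$$
The tilt is integrable if $\mathsf A\succ0$. In that case Woodbury's formula gives $w_t=[g,\mathsf A^{-1}g]$. As $t\to\infty$, we have $b_t\to b=1/\lambda_\star$, $\gamma\mathbb EV\to b-1$ and $\lim\gamma\mathbb EV^2<b^2$.

*Coercivity of $\mathsf A_0$.* Given $f$, put $K=\operatorname{Cov}(f,B\mid R_0,\dots,R_t)$, $x_j=\mathbb E[K\phi_j]$ and $y_j=\mathbb E[KG_j]$. Then
$$[f,\mathsf A_0f]=|\!|\!|f|\!|\!|^2-\|x\|^2/b_t+\|x+\sqrt\gamma y\|^2 .$$
Fix a small $\eta>0$, and put $\epsilon=1/b_t-\eta$ and $\mathcal N=|\!|\!|f|\!|\!|^2-\eta\,\mathbb EK^2$. We have
$$\|x+\sqrt\gamma y\|^2\ge\epsilon\|x\|^2-\frac{\epsilon\gamma}{1-\epsilon}\|y\|^2,\qquad\|x\|^2\le\mathbb EK^2,\qquad\|y\|^2\le\mathcal N\,\mathbb E\frac V{1-\eta V}.$$
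The last bound uses Cauchy–Schwarz, the inequality $\mathcal N\ge\mathbb E[K^2(1/V-\eta)]$, and independence of $G$ and $V$. Therefore
$$[f,\mathsf A_0f]\ge\mathcal N\Big(1-\frac{\epsilon\gamma}{1-\epsilon}\,\mathbb E\frac V{1-\eta V}\Big).$$
As $t\to\infty$, the bracket tends to $\eta(b^2-\lim\gamma\mathbb EV^2)/(b-1)+O(\eta^2)$, which is positive. Also $\mathcal N\ge(1-\eta\|V\|_\infty)|\!|\!|f|\!|\!|^2$. So $\mathsf A_0^{-1}$ is bounded uniformly for large $t$.

*Inverting $\mathsf A_0$.* Let $h$ be a function of $(B,R_t)$ with bounded norm, and try $f=h+(a\cdot G)B$. Then $y=a\,\mathbb EV$. The vector $x$ is affine in $a$, with linear part of norm at most $(\mathbb EV^2)^{1/2}$. So the equation $a=-\sqrt\gamma\,x/b_{t+1}$ is a contraction and has a bounded solution.

For this solution $x+\sqrt\gamma y=x/b_{t+1}$, and
$$\mathsf A_0f=h+(b_{t+1}^{-1}-b_t^{-1})(x\cdot\phi)B=h+o(1).$$
Since $(a\cdot G)B$ is orthogonal to functions of $(B,R_t)$, we get $[h',\mathsf A_0^{-1}h]=[h',h]+o(1)$ for all such $h,h'$.

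*The rank-two part.* Replacing $m_t$ by $m_{t+1}$ changes $q$ and $q'$ by $o(1)$. By Woodbury's formula, the positivity of $\mathsf A$ and the limit of $w_t$ are determined by the scalar-channel operator
$$\mathsf A_\infty=\mathrm{Id}-\tfrac\gamma2(\tilde Z^2)^{\otimes2}+\gamma b\,(M\tilde Z)^{\otimes2}.$$
Using (13) and $\gamma\mathbb Ev=1-1/b$, its determinant is
$$\tfrac b2\,(1-\gamma\mathbb Ev^2)(2-\gamma\Lambda)>0 .$$
It has at most one non-positive eigenvalue, so $\mathsf A_\infty\succ0$.

Finally, let $f=g+cZ^2$ with $c=\gamma\rho(g)/(2-\gamma\Lambda)$. By (13), $[f,\tilde Z^2]=2c/\gamma$ and $[f,M\tilde Z]=-2c/(\gamma b)$. Hence $\mathsf A_\infty f=g$ modulo functions of $R$, and
$$w_t\to[g,f]=[g,g]-c\,\rho(g)=w(g).\qquad∎$$
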